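# When is stable commutator length rational in a tree of abelian groups?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Susse proved that stable commutator length (scl) is piecewise rational linear in amalgams of free abelian groups over a common subgroup. We determine exactly which finite trees of finitely generated abelian groups have this property. If the tree is *nested*, scl is piecewise rational linear and computable. If it is reduced and not nested, some element has irrational scl. As consequences, we disprove Calegari's rationality conjecture for 3-manifold groups and classify the right-angled Artin groups in which scl is rational.

## 1. Introduction

Let $B_1(G)$ be the space of null-homologous real 1-chains of a group $G$. The group is *PQL* if scl is piecewise rational linear on every finite-dimensional rational subspace of $B_1(G)$.

**Known results.** Calegari proved that free groups [2] and free products of abelian groups [3] are PQL. Susse [13] proved this, with an algorithm, for amalgams $A*_{\mathbb Z^k}B$ of free abelian groups, and for several free abelian groups amalgamated over one common subgroup. His motivation was Calegari's conjecture that all compact 3-manifold groups are PQL (see [13, §1]).

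The strongest later result is due to Chen [5]. A graph of groups is PQL if scl vanishes on the vertex groups and, in each vertex group, the edge groups are central and mutually commensurable.

Finitely presented groups with irrational scl were found by Zhuang [14] and by Fournier-Facio and Lodha [8], using groups of circle homeomorphisms. To my knowledge, no example was known among 3-manifold groups or right-angled Artin groups.

**New results.** A *tree of abelian groups* is a graph of groups over a finite tree $\Gamma$ whose vertex groups $G_v$ are finitely generated abelian. It is *reduced* if no edge group equals an adjacent vertex group. This can always be arranged by collapsing edges.

Call the tree **nested** if, for all vertices $u,v,w$, one of the groups $G_u\cap G_v$ and $G_u\cap G_w$ has a finite-index subgroup contained in the other.

**Theorem A.** *Let $G$ be the fundamental group of a tree of abelian groups.*

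1. *If the tree is nested, then $G$ is PQL, and there is an algorithm computing scl on rational chains.*
2. *If the tree is reduced and not nested, then some $g\in[G,G]$ has $\operatorname{scl}(g)\in\mathbb Q+\frac{\sqrt2}{12}$.*

Susse's amalgams are nested. So are the trees of abelian groups satisfying Chen's hypothesis, since all their edge groups are commensurable. Part (1) also allows edge groups of different ranks. For example, it covers $(F_2\times\mathbb Z)*\mathbb Z$ and all finite free products of Susse's groups, including free products of torus knot groups. Part (2) shows that the hypothesis of part (1) is optimal. Chen's theorem also treats graphs with cycles and nonabelian vertex groups, which Theorem A does not.

A basic non-nested example is the right-angled Artin group of the path with four vertices,
$$A(P_4)=\langle p,a,b,q\mid [p,a],[a,b],[b,q]\rangle=\mathbb Z^2*_{\mathbb Z}\mathbb Z^2*_{\mathbb Z}\mathbb Z^2 .$$

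**Corollary B.** *The fundamental group of some closed orientable graph 3-manifold contains an element of irrational scl. In particular, Calegari's conjecture is false.*

**Theorem C.** *For the right-angled Artin group $G$ of a finite graph, the following are equivalent:*

1. *$G$ is PQL;*
2. *scl is rational on $[G,G]$;*
3. *the graph contains neither $P_4$ nor the disjoint union of a 4-cycle and a vertex as an induced subgraph.*

Section 3 proves Theorem A(1). Section 4 constructs an arithmetic optimization problem with optimum $1+2\sqrt2$. Section 5 realizes this problem by scl in a model group, and Section 6 transfers the value to every reduced non-nested tree. Section 7 proves Corollary B and Theorem C.

## 2. Surfaces

Surfaces are compact and oriented, with no closed components. We write $\chi^-(S)$ for the Euler characteristic after deleting disk components. We use three standard facts; see [1, Chapter 2] and [6, §2].

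**(S1)** The function scl is a seminorm on $B_1(G)$ and does not increase under homomorphisms. It vanishes on $g^n-ng$, on $hgh^{-1}-g$, and on $gh-g-h$ when $g$ and $h$ commute. We call a chain *null* if its scl is zero.

**(S2)** Let $c=\sum n_ig_i\in B_1(G)$ with $n_i\in\mathbb N$, and represent the $g_i$ by loops in a $K(G,1)$. A map of a surface is *admissible of degree $D$* if each boundary component covers one of these loops positively, with total degree $Dn_i$ over the $i$th loop. Then $2\operatorname{scl}(c)$ is the infimum of $-\chi^-(S)/D$ over admissible surfaces.

**(S3)** [1, Theorem 2.101] If $g_1,\dots,g_k\in G$ have infinite order, then
$$\operatorname{scl}_{G*F(y_2,\dots,y_k)}\Big(g_1\prod_{i=2}^k y_ig_iy_i^{-1}\Big)=\operatorname{scl}_G\Big(\sum g_i\Big)+\frac{k-1}2 .$$

**Lemma 2.1.** *Let $\mathcal A\subset G$ be either an abelian subgroup that injects into $H_1(G;\mathbb R)$, or the union of the vertex groups when $G$ is a tree of abelian groups. Every null-homologous rational chain supported on $\mathcal A$ is null.*

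*Consequently, let $c\in B_1(G)$ be integral. If $S$ has no disk components and $\partial S$ represents $c$ plus a chain supported on conjugates of $\mathcal A$, then $2\operatorname{scl}(c)\le-\chi(S)$.*

*Proof.* In the first case, clear denominators. By (S1) the chain is then equivalent to one element of $\mathcal A$, which must be trivial. In the second case, rational chains on $\mathcal A$ modulo null chains form a quotient of
$$\Big(\bigoplus_vG_v\otimes\mathbb Q\Big)\Big/(\text{edge identifications})=H_1(G;\mathbb Q).$$
The last assertion follows from (S1) and (S2). ∎

**Cutting.** We use the decomposition of surfaces from [3, 5, 13]. In a graph of spaces, represent loops as concatenations of based loops in vertex spaces and *crossings* of edge cylinders along their base segments. The part between two consecutive crossings is a *corner*. It is labelled by an element of a vertex group.

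Suppose $\partial S$ maps to such loops. Make the map transverse to the edge spaces. Their preimage consists of arcs and circles, and we cut along **the arcs only**. Each arc pairs two opposite crossings of one edge and is labelled by an element of that edge group. The resulting components are *pieces*, and
$$-\chi(S)=\#\{\text{arcs}\}-\sum_{\text{pieces }P}\chi(P).\tag{1}$$

A boundary component of a piece is either an uncut component of $\partial S$ or a *polygon*. A polygon alternates between corners and *sides*, which are copies of arcs. If a corner ends at a crossing $x$ paired with $x'$, the next corner of the polygon is the one beginning at $x'$. All corners of a polygon lie at one vertex. If the polygon bounds a disk, the product of its corner and side labels is trivial in that vertex group.

## 3. Nested trees are PQL

### 3.1. Linear algebra

Let $G$ be a tree of abelian groups over $\Gamma$. The group $H_1(G;\mathbb Z)$ is an iterated pushout of injections of abelian groups. Hence each $G_v$ injects into it, and the subgroups generated on the two sides of an edge $e$ intersect in $G_e$. It follows that $G_u\cap G_v$, computed in $G$ or in homology, is the intersection of the edge groups between $u$ and $v$.

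Put $V=H_1(G;\mathbb Q)$, $V_v=G_v\otimes\mathbb Q$ and $V_e=G_e\otimes\mathbb Q$. For $x\in V$, the set
$$\Gamma_x=\{v:x\in V_v\}$$
is empty or spans a subtree, with which we identify it.

**Lemma 3.1.** *The tree is nested if and only if any two intersecting subtrees $\Gamma_x,\Gamma_y$ are comparable under inclusion.*

*Proof.* The spaces $V_u\cap V_v$ and $V_u\cap V_w$ are incomparable exactly when there are $x,y$ with $u\in\Gamma_x\cap\Gamma_y$, $v\in\Gamma_x\setminus\Gamma_y$ and $w\in\Gamma_y\setminus\Gamma_x$. ∎

Assume for the rest of this section that the tree is nested. Let $\mathcal N$ consist of the nonempty $\Gamma_x$, including $\Gamma_0=\Gamma$, and all single vertices. Any two members are disjoint or comparable.

For $\Theta\in\mathcal N$ put $V_\Theta=\bigcap_{v\in\Theta}V_v$. Set $U_\Gamma=V_\Gamma$. For $\Theta\ne\Gamma$, let $U_\Theta$ be a complement of $V_{\Theta'}$ in $V_\Theta$, where $\Theta'$ is the smallest member properly containing $\Theta$. Then
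$$V_v=\bigoplus_{\Theta\ni v}U_\Theta,\qquad V_e=\bigoplus_{\Theta\supset e}U_\Theta .$$
For the second equality, let $\Theta$ be the smallest member containing $e$. Every $x\in V_e$ has $\Gamma_x\supset\Theta$, so $V_e=V_\Theta$.

By lifting multiples of a basis, choose a free abelian group $L_\Theta\le\bigcap_{v\in\Theta}G_v$ that maps isomorphically onto a lattice in $U_\Theta$. Then
$$L_v=\bigoplus_{\Theta\ni v}L_\Theta\le G_v,\qquad L_e=\bigoplus_{\Theta\supset e}L_\Theta\le G_e$$
have finite index. In this section, vertex groups are written additively.

### 3.2. Diagrams

Fix loops $g_1,\dots,g_k$, none conjugate into a vertex group. Let $\hat g_i\in B_1(G)$ be $g_i$ minus the formal sum of its corner labels. Define the seminorm
$$\sigma(t)=2\operatorname{scl}\Big(\sum t_i\hat g_i\Big).$$

An abstract *side* is a triple $(x,x',\gamma)$, where $x,x'$ are opposite crossings of an edge $e$ on these loops and $\gamma\in G_e$. Its *opposite* is $(x',x,-\gamma)$. An abstract *polygon* is a nonempty cyclic sequence of sides $(x_l,x_l',\gamma_l)$ in which $x_{l+1}$ is the crossing following $x'_l$. It includes the corners between these crossings.

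A *diagram* consists of finitely many polygons, a perfect matching of their sides into opposite pairs, and a set of *marked* polygons, each with total label zero. Its corners join up to cover each $g_i$ with some degree $n_i$. Its *cost* is
$$z=\#\{\text{matched pairs}\}-\#\{\text{marked polygons}\}.$$

Given a diagram, fill each marked polygon with a disk. Fill each other polygon with an annulus whose second boundary lies in a vertex space. Glue the matched sides. Every component has a boundary loop of infinite order, so none is a disk. By (1) and Lemma 2.1,
$$\sigma(n)\le z.\tag{2}$$

Conversely, let $t\in\mathbb N^k$ and let $S$ be admissible of degree $D$ for $\sum t_i\hat g_i$, with negative terms written as inverses. Delete the disk components, cut, and mark the polygons bounding disk pieces. This gives a diagram with
$$n=Dt,\qquad z\le-\chi^-(S).\tag{3}$$

The *type* of a side remembers $x$, $x'$ and the class of $\gamma$ in $G_e/L_e$. There are finitely many types, and none is its own opposite. Choose a representative label for each type, giving opposite labels to opposite types.

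A *pattern* is defined like a diagram, except that only the types of sides are recorded and no condition is imposed on marked polygons. For a polygon $P$ at $v$, let $r(P)\in G_v$ be the sum of its corner labels and its representative side labels. Let $r_\Theta(P)$ be the $U_\Theta$-component of the image of $r(P)$ in $V_v$.

The polygons and matched pairs of a pattern form a graph mapping to $\Gamma$. A *$\Theta$-cluster* is a component of the preimage of $\Theta$.

**Lemma 3.2.** *A pattern comes from a diagram if and only if:*

* *(i) $r(P)\in L_v$ for every marked polygon $P$ at $v$;*
* *(ii) for each $\Theta\in\mathcal N$, the sum of $r_\Theta(P)$ is zero on every $\Theta$-cluster with no unmarked polygon.*

*Proof.* We must correct the label of each matched pair over $e$ by an element of $L_e$, so that each marked polygon has total label zero. This requires (i). Given (i), the equations split into one system for each $L_\Theta$.

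That system asks for an $L_\Theta$-valued flow on each $\Theta$-cluster, with prescribed divergence at the marked polygons. On a finite connected graph, a function is a divergence exactly when its sum is zero. An unmarked polygon can absorb any remainder. ∎

### 3.3. Semilinearity

A subset of $\mathbb N^d$ is *semilinear* if it is a finite union of sets $b+\mathbb Np_1+\dots+\mathbb Np_l$. We use two classical theorems, both effective.

* Semilinear sets are exactly the sets definable in Presburger arithmetic [9]. In particular, imposing a Boolean combination of linear equations and congruences preserves semilinearity.
* The letter-count vectors of a context-free language form a semilinear set (Parikh's theorem [10]).

Conversely, every semilinear set is the set of letter counts of a regular language.

The *count vector* of a collection of polygons records the number of sides of each type, the number of marked polygons and the number of unmarked polygons.

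Regard a $\Theta$-cluster abstractly, as a connected collection of polygons over $\Theta$ in which exactly the sides over edges of $\Theta$ are matched. Call it *valid* if it satisfies (i), and satisfies (ii) for all members of $\mathcal N$ contained in $\Theta$. Let $\mathcal S_\Theta$ be the set of count vectors of valid $\Theta$-clusters.

**Lemma 3.3.** *Each $\mathcal S_\Theta$ is effectively semilinear.*

*Proof.* The sum of $r_\Theta(P)$ over a $\Theta$-cluster is a rational linear function of its count vector. So condition (ii) for $\Theta$ itself is a Presburger condition on that vector.

If $\Theta$ is a vertex, a cluster is a single polygon. Polygons are the closed walks in a finite directed graph, so their counts are semilinear. Condition (i) is a system of congruences. This settles the base case.

Otherwise, the maximal members of $\mathcal N$ properly contained in $\Theta$ partition its vertices. Call them its *children*. Call a side type *new* if it lies over an edge of $\Theta$ that is in no child. A valid $\Theta$-cluster is obtained from valid child clusters by matching all new sides, subject to connectedness and to (ii) for $\Theta$.

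A connected perfect matching of the new sides exists exactly when both of the following hold:

* opposite new types occur equally often;
* some partial matching joins the child clusters into a tree.

Indeed, once such a tree is chosen, the remaining new sides can be matched arbitrarily. The first condition is linear. It remains to prove that the count vectors of these trees are semilinear.

By induction, choose a regular language $R$ whose letter counts form the union of the sets $\mathcal S_{\Theta_1}$ over the children $\Theta_1$. Define a grammar with a start symbol and a nonterminal $Z_\tau$ for each new type $\tau$.

The start symbol produces any word of $R$, with $Z_{\bar\tau}$ optionally inserted after each occurrence of each new type $\tau$. Here $\bar\tau$ is the opposite type. The symbol $Z_\tau$ has those same productions in which at least one occurrence of $\tau$ receives no insertion. This occurrence is reserved for gluing to the parent.

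The right-hand sides form regular sets, so the generated language is context-free. Its letter counts are exactly the count vectors of trees of valid child clusters. Parikh's theorem completes the induction. ∎

**Proof of Theorem A(1).** By Lemma 3.2, the count vectors of diagrams are the finite sums of elements of $\mathcal S_\Gamma$. The pair $(n,z)$ is a rational linear function of the count vector.

Let $\mathcal C\subset\mathbb R^{k+1}$ be the closed convex cone generated by all such pairs. By Lemma 3.3, it is generated by the images of finitely many base vectors and periods. It is therefore a computable rational polyhedral cone.

Since $\sigma$ is a seminorm, (2) gives $\sigma(t)\le z$ on $\mathcal C$. Together with (3) and (S2), this yields
$$\sigma(t)=\min\{z:(t,z)\in\mathcal C\}$$
for rational $t\ge0$, and hence for all $t\ge0$ by continuity. The other orthants are handled by replacing some $g_i$ by their inverses.

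By Lemma 2.1, every finite-dimensional rational subspace of $B_1(G)$ lies, modulo null chains, in the span of finitely many $\hat g_i$. So $G$ is PQL, and the displayed linear program computes scl. ∎

## 4. An arithmetic problem with irrational optimum

This section involves no group theory. Storing information in prime exponents is an idea from Minsky's counter machines [11] and Conway's FRACTRAN [7].

A *token* is a symbol $F_i(t)$ or $B_i(t)$, with $i\in\{0,1,2\}$ and *value* $t\in\mathbb Z$, or the blank $\bullet$, which has value $0$. Thus there are seven kinds of token.

Consider the following thirteen weighted rules. We abbreviate $o_l=2n_l+1$. In R1–R3, the index $i$ runs over $0,1,2$.

| Rule | Inputs → outputs | Equation | Weight |
|---|---|---|---|
| R1 | $F_i(3n_1)\to F_i(4n_2),\ \bullet$ | $n_1-n_2=0$ | $10$ |
| R2 | $F_i(3n_1+1)\to B_i(3n_2+1),\ \bullet$ | $n_1-n_2=0$ | $4,2,8$ for $i=0,1,2$ |
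| R3 | $B_i(4n_1),\ \bullet\to B_i(3n_2)$ | $n_1-n_2=0$ | $10$ |
| R4 | $B_i(o_1),\ B_i(o_2)\to F_{i+1}(o_3)$ | $n_1+n_2-2n_3=0$ | $2,1$ for $i=0,1$ |
| R5 | $B_2(o_1),\ B_2(3o_2)\to F_0(9o_3)$ | $n_1+n_2-2n_3=0$ | $4$ |
| R6 | $\bullet,\ \bullet\to F_2(2n+1)$ | none | $7$ |

Each rule has three positions, called *ports*. The output of R6 is the *source* port. For a port $j$, let $\mu_j$ be the weight of its rule. Let $\xi_j$ be the coefficient of its parameter in the equation, with $\xi_j=0$ for blank ports and for the source. Put $\mu=\sum_j\mu_j$.

An *item* is a pair $(j,n)$ of a port and an integer parameter. We require $n=0$ at blank ports, allow any $n\in\mathbb Z$ at the source, and require $n\ge0$ elsewhere. Each item carries a token according to the table.

* An *instance* consists of three items, one at each port of a rule, satisfying its equation.
* A *match* consists of an input item and an output item carrying the same token.
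* A *family of degree $D$* is a multiset with exactly $D\mu_j$ items at each port $j$.

For a family $\Omega$, let $\|\Omega\|$ be the sum of $\max(n,0)$ over its source items. Put
$$\theta=1+2\sqrt2 .$$

**Lemma 4.1.** *Let $\Omega$ be a family of degree $D$. Suppose all but $\delta_1$ of its items can be partitioned into instances, and all but $\delta_2$ can be partitioned into matches. Then*
$$\|\Omega\|\ge\theta D-2(\delta_1+\delta_2).$$

*Proof.* Let $\rho=2-2\sqrt2$. Then
$$-1<\rho<0,\qquad \rho^2=4+4\rho,\qquad 4(1-\rho)=28/\theta .$$
Call an integer $t$ *good* if $t>0$ and its lowest nonzero ternary digit is $1$. For good $t$, put $\ell(t)=v_3(t)+\lfloor v_2(t)/2\rfloor$, where $v_2$ and $v_3$ are the usual valuations. Define $\Phi(\bullet)=0$ and
$$\Phi(F_i(t))=\Phi(B_i(t))=2^i\rho^{\ell(t)}\quad\text{if $t$ is good},$$
$$\Phi(F_i(t))=8,\qquad\Phi(B_i(t))=-8\quad\text{otherwise}.$$

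We claim that in each instance of R1–R5, the total value of $\Phi$ on the outputs is at least its total on the inputs.

For R1 and R3, the numbers $3n$ and $4n$ are either both not good, or both good with the same $\ell$. For R2, the number $3n+1$ is good. So equality holds for these rules.

Consider R4 or R5. If an input value is not good, the input total is at most $-4$, while the output is at least $-4$. If the input values are good and the output value is not, the input total is at most $8$, which is the output.

In the remaining case $o_1,o_2,o_3$ are good and odd, and $o_1+o_2=2o_3$. If $v_3(o_1)\neq v_3(o_2)$, the lowest nonzero ternary digit would be $1$ on the left and $2$ on the right. Hence all three numbers have the same $3$-adic valuation, and so the same $\ell$. Equality follows, using $\rho^2=4+4\rho$ for R5. This proves the claim.

For an item, let $u$ be $\Phi$ of its token, with sign $+$ for outputs and $-$ for inputs. Matches cancel and $|u|\le8$, so
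$$\sum_\Omega u\le8\delta_2 .$$
Put $u'=u-4+\frac{28}{\theta}\max(n,0)$ on source items, and $u'=u$ on the others. A source item has $u=8$ if $n<0$, $u=4$ if $n=0$, and $u\ge4\rho$ if $n\ge1$. Hence $u'\ge0$ on source items.

Thus $u'$ has nonnegative sum on every instance, and $u'\ge-8$ everywhere. There are $7D$ source items, so
$$-8\delta_1\le\sum_\Omega u'\le 8\delta_2-28D+\frac{28}\theta\|\Omega\| .$$
The lemma follows because $8\theta/28<2$. ∎

**Lemma 4.2.** *There are a positive integer $K$ and families $\Omega_D$ of degree $D$, each partitioned into instances, such that:*

* *all parameters are nonnegative, and their sum is at most $KD$;*
* *all but $o(D)$ items can be partitioned into matches;*
* $\|\Omega_D\|=\theta D+o(D)$.

*Proof.* We first assign real masses to instances. Let $r=(\sqrt2-1)/2$, so that $r^2+r=1/4$ and $4r<1$. For $k\ge0$ put $x_k=4(1-r)r^k$. Then
$$\sum x_k=4,\qquad x_0=7-\theta,\qquad x_0+x_1=\theta,\qquad x_{k+1}+x_{k+2}=x_k/4.\tag{4}$$
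Assign masses as follows:

* R5 with $o_1=o_2=o_3=3^k$ has mass $x_k$.
* R4 with $o_1=o_2=o_3=3^{k+2}$ has mass $x_k/2$ for $i=0$, and $x_k/4$ for $i=1$.
* R6 has mass $7-\theta$ at $n=0$, and mass $\theta$ at $n=1$.

By (4), for all $i$ and $k$, the output mass of $F_i(3^k)$ equals the input mass of $B_i(3^k)$. Send this mass along the sequence
$$F_i(3^k)\to F_i(4\cdot3^{k-1})\to\dots\to F_i(4^k)\to B_i(4^k)\to\dots\to B_i(3^k),$$
which uses R1 $k$ times, R2 once and R3 $k$ times.

The three rules R2 receive total masses $4,2,8$. Put $J=\sum(k+2)x_k=8+4r/(1-r)$. The three rules R1, and likewise the three rules R3, receive masses $J$, $J/2$ and $J/4+\theta$. Each of these is less than $10$. Raise them to $10$ using the instances with zero parameters.

Now each rule has total mass equal to its weight. Each token has equal input and output mass; for the blank, both are $44$. The mass-weighted sum of all parameters is finite, since $\sum(k+1)(4r)^k<\infty$. Let $K$ be an integer exceeding this sum.

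For an instance of mass $\lambda$, take $\lfloor D\lambda\rfloor$ copies. The masses are summable, so the total rounding error is $o(D)$ by dominated convergence. Restore the exact count of each rule by adding instances with zero parameters. The resulting family has the stated properties. ∎

## 5. A model element with irrational scl

Let $a^{\mathbb Q}$ and $b^{\mathbb Q}$ be copies of $\mathbb Q$, written multiplicatively, and put
$$H=(a^{\mathbb Q}*\langle q\rangle)\times(b^{\mathbb Q}*\langle p\rangle).$$
Let $\psi:A(P_4)\to H$ send each generator to the element with the same name. For a free group $F$, extend it by the identity to $\psi:A(P_4)*F\to H*F$.

The abelian subgroups $A=\langle a,b\rangle\le A(P_4)*F$ and $\bar A=a^{\mathbb Q}\times b^{\mathbb Q}\le H*F$ satisfy the hypothesis of Lemma 2.1.

**Proposition 5.1.** *There are a finitely generated free group $F$ and an element $g$ in the commutator subgroup of $A(P_4)*F$ such that*
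$$\operatorname{scl}_{A(P_4)*F}(g)=\operatorname{scl}_{H*F}(\psi g)\in\mathbb Q+\tfrac{\sqrt2}{12}.$$

### 5.1. Encoding items

Number the rules $l=1,\dots,13$. Give the three ports of rule $l$ the codes
$$\gamma_j=10^{2l},\quad10^{2l+1},\quad-11\cdot10^{2l}.$$
All codes are $1$ modulo $3$. Three codes, with repetitions allowed, sum to zero only when they are the three codes of one rule. With one negative code this follows from decimal expansion. Two negative codes would make a power of $10$ divisible by $11$.

Let $N=3\cdot10^{28}$, and number the kinds of token $\tau=1,\dots,7$. For an item $(j,n)$ carrying a token of kind $\tau$ and value $t$, put
$$X(j,n)=\gamma_j+N\xi_jn,\qquad Y(j,n)=\pm(\tau+Nt),$$
with sign $+$ for outputs and $-$ for inputs. Reducing modulo $N$ gives two facts.

**(E1)** Always $X\equiv1\pmod 3$. Three items have $X$-sum zero exactly when they form an instance.

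**(E2)** Always $Y\ne0$. Two items have $Y$-sum zero exactly when they form a match.

Both functions are affine in $n$. Hence $a^{X(j,n)}b^{Y(j,n)}=z_jh_j^{\,n}$ for some $z_j,h_j\in A$, and $h_j\ne1$ when $j$ is not blank.

### 5.2. The chain

Define a finite directed graph $\Delta$ with vertices $v_+$, $v_-$, and $(j,+)$, $(j,-)$ for each port $j$. Each edge $e$ has a label $\lambda_e\in A(P_4)$ and a weight $m_e$:

| Edge | Label | Weight |
|---|---|---|
| $v_\pm\to(j,\pm)$ | $b^{\gamma_j}\,p\,z_j$ | $\mu_j$ |
| $(j,\pm)\to v_\mp$ | $q^{\pm1}p^{-1}$ | $\mu_j$ |
| loop at $(j,\pm)$, for $j$ not blank | $h_j$ | $K$ |
| second loop at $(j,\pm)$, for $j$ the source | $h_j^{-24}$ | $K$ |

Call a closed walk *short* if it uses only loops, and *long* otherwise. The label of a short walk lies in $A$. The label of a long walk is a cyclic product, with alternating signs, of *syllables*
$$b^{\gamma_j}\,p\,a^Xb^Yq^{\pm1}p^{-1}=(a^Xb^{\gamma_j})\,(p\,b^Yq^{\pm1}p^{-1}).\tag{5}$$
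Each syllable belongs to an item $(j,n)$, where $n$ is the total exponent of $h_j$ contributed by the loops.

Let $F_0$ be free on letters $y_v$ indexed by the vertices of $\Delta$. For an edge $e$ from $v$ to $v'$, put
$$w_e=y_v^{-1}\lambda_e\,y_{v'}\,a .$$
Incoming and outgoing weights agree at every vertex, so each $y_v$ has exponent sum zero in $\sum m_ew_e$. The same holds for $p$ and $q$. Choose $w_0\in A$ so that
$$c=w_0+\sum_em_ew_e$$
is null-homologous in $A(P_4)*F_0$, omitting $w_0$ if it is trivial. Put $m=\sum m_e$ and
$$\Lambda=m+\frac\mu3-\frac{K-\theta}{12}.$$
We prove that $2\operatorname{scl}(c)\le\Lambda\le2\operatorname{scl}(\psi c)$.

### 5.3. The upper bound

Take $\Omega_D$ from Lemma 4.2. Let $\omega\mapsto\omega^*$ be the involution that exchanges matched items and fixes the $o(D)$ others.

For each instance in the partition of $\Omega_D$, take two hexagons, called positive and negative. Three alternate sides of each hexagon read $a^Xb^{\gamma_j}$ for the three items. The other three sides are constant. The boundary word is trivial, so the map extends over the hexagon.

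For each item $\omega$, take a rectangle with two opposite constant sides. Its other sides read
$$p\,b^{Y(\omega)}qp^{-1}\quad\text{and}\quad p\,b^{Y(\omega^*)}q^{-1}p^{-1}.$$
Their product is conjugate to $b^{Y(\omega)+Y(\omega^*)}$, which is trivial if $\omega$ is matched. If $\omega$ is unmatched, puncture the rectangle, creating a boundary loop in $A$.

Glue one constant side of this rectangle to the constant side following $\omega$ on its positive hexagon. Glue the other to the constant side following $\omega^*$ on its negative hexagon. The resulting surface $S'$ has
$$-\chi(S')=D\mu-\tfrac23D\mu+o(D).$$

By (5), its boundary, apart from punctures, reads a collection of long walks. These contain each item once with each sign. They use each non-loop edge $e$ exactly $Dm_e$ times, each loop $h_j$ at most $KD$ times, and no second loop.

Add short walks so that every edge $e$ is used exactly $Dm_e$ times. At each of the two source vertices, $(K-\theta)D+o(D)$ copies of $h_j$ remain. We can therefore arrange that $(K-\theta)D/12+o(D)$ of the short walks consist of 24 copies of $h_j$ and one copy of $h_j^{-24}$. These walks have trivial label.

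For a closed walk $e_1\cdots e_k$, take $k$ punctured squares with boundary words $w_{e_i}$, and glue them cyclically along their $y$-sides. Suitably oriented, the result has Euler characteristic $-k$ and boundary
$$w_{e_1}+\dots+w_{e_k}+(\lambda_{e_1}\cdots\lambda_{e_k})^{-1}+a^{-k}.$$
Do this for all our walks. Glue the surfaces of the long walks to $S'$, and cap the trivial labels of the short walks with disks.

The resulting surface has $-\chi=\Lambda D+o(D)$. Every component has some $w_e$ in its boundary, so none is a disk. The boundary is $Dc$ plus a chain supported on $A$. Lemma 2.1 gives $2\operatorname{scl}(c)\le\Lambda$.

### 5.4. The lower bound

Let $S$ be admissible of degree $D$ for $\psi c$ in $H*F_0$. View this group as a graph of groups with one vertex group $H$ and a loop with trivial edge group for each $y_v$. Cut $S$ as in Section 2. There are $Dm$ arcs.

A corner $\lambda_e$ can be followed in a polygon only by a corner $\lambda_{e'}$ such that $e'$ starts where $e$ ends. A corner given by the final letter $a$ of some $w_e$ can be followed only by another such corner. So each polygon reads either a closed walk in $\Delta$ or a positive power of $a$.

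The walks use each edge $e$ exactly $Dm_e$ times. Hence the syllables of the long walks form a family $\Omega$ of degree $2D$.

Let $d$ be the number of disk pieces, and let $S'$ be the union of the other pieces. By (1),
$$-\chi(S)=Dm-d-\chi(S').\tag{6}$$

A long walk has nontrivial label, because its projection to $a^{\mathbb Q}*\langle q\rangle$ is cyclically reduced. A short walk with trivial label must lie at a source vertex and use the loop $h_j$ at least 24 times. A source syllable with parameter $n$ uses that loop at least $\max(n,0)$ times. Therefore
$$24d\le2KD-\|\Omega\|.\tag{7}$$

Now map $S'$ to each factor of $H$, killing $F_0$, and cut again. Boundary components other than the long walks map into the vertex group and need no crossings. Since $S'$ has no disk components, every new disk piece is bounded by a polygon.

*First factor.* A syllable becomes $a^Xq^{\pm1}$. Cutting at $q$ gives $D\mu$ arcs and $2D\mu$ corners, one for each item. By (E1), the number of corners of a disk is divisible by $3$, and a disk with three corners is an instance.

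Let $\delta_1$ be the number of items not in a disk with three corners. There are at most $(2D\mu-\delta_1)/3+\delta_1/6$ disks, so
$$-\chi(S')\ge D\mu/3+\delta_1/6 .\tag{8}$$

*Second factor.* A syllable becomes $b^{\gamma_j}p\,b^Yp^{-1}$. Cutting at $p$ gives $2D\mu$ arcs. The corners $b^{\gamma_j}$ run from $p^{-1}$ to $p$, and the corners $b^Y$ run from $p$ to $p^{-1}$. Hence no polygon contains both kinds.

A disk of the first kind has at least three corners, since $\gamma_j\equiv1\pmod3$. By (E2), a disk of the second kind has at least two corners, and it is a match if it has exactly two.

Let $\delta_2$ be the number of items not in these matches. There are at most
$$\tfrac23D\mu+\tfrac12(2D\mu-\delta_2)+\tfrac13\delta_2$$
disks, so
$$-\chi(S')\ge D\mu/3+\delta_2/6 .\tag{9}$$

Put $\delta=\delta_1+\delta_2$. Averaging (8) and (9) gives
$$-\chi(S')\ge D\mu/3+\delta/12 .$$
Lemma 4.1 gives $\|\Omega\|\ge2\theta D-2\delta$, so (7) yields
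$$d\le(K-\theta)D/12+\delta/12 .$$
Substituting into (6), the terms in $\delta$ cancel, and $-\chi(S)\ge\Lambda D$. Hence $2\operatorname{scl}(\psi c)\ge\Lambda$.

**Proof of Proposition 5.1.** By monotonicity and the two bounds,
$$\operatorname{scl}(c)=\operatorname{scl}(\psi c)=\Lambda/2\in\mathbb Q+\tfrac{\sqrt2}{12}.$$
Write $c=g_1+\dots+g_k$, repeating terms as needed. All $g_i$ and $\psi g_i$ have infinite order. Apply (S3) in both groups, with $F=F_0*F(y_2,\dots,y_k)$. The resulting element $g$ has exponent sum zero in every generator, so it lies in the commutator subgroup. ∎

## 6. Transferring the value

Fix $F$ and $g$ from Proposition 5.1, and let $\mathcal Y$ be a basis of $F$. The following proposition includes Theorem A(2).

**Proposition 6.1.** *Let $G$ be either* (I) *the group of a reduced non-nested tree of abelian groups, or* (II) *$(F_2\times F_2)*\mathbb Z$. There is a homomorphism $\varphi:A(P_4)*F\to G$ with $\operatorname{scl}_G(\varphi g)=\operatorname{scl}(g)$.*

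We replace generators by long words with little overlap, in the spirit of Calegari and Walker [4].

### 6.1. The homomorphism

*Case I.* By Lemma 3.1, there are $a,b\in V$ whose subtrees $\Gamma_a,\Gamma_b$ intersect and are incomparable. Pass to multiples so that $a$ lies in every vertex group over $\Gamma_a$, and $b$ in every vertex group over $\Gamma_b$. They are then commuting elements of $G$.

Choose an edge $e_1$ from $\Gamma_a\cap\Gamma_b$ to $\Gamma_a\setminus\Gamma_b$, and an edge $e_2$ from $\Gamma_a\cap\Gamma_b$ to $\Gamma_b\setminus\Gamma_a$. Put $E_i=G_{e_i}$. Collapsing all other edges gives
$$G=G_1*_{E_1}G_0*_{E_2}G_2,\qquad a\in E_1,\quad b\in E_2 .$$

Since the tree is reduced, the original vertex group at the far end of $e_i$ contains an element $s_i\notin E_i$. The original vertex groups are abelian. Therefore $E_1$ commutes with $s_1$ and $b$, and $E_2$ commutes with $s_2$ and $a$.

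Finally, $a\notin V_{e_2}$ and $b\notin V_{e_1}$. Two linear functionals on $V$ thus give a homomorphism $\pi:G\to\bar A\le H$ with
$$\pi(a)=a,\qquad\pi(b)=b,\qquad\pi(E_1)\subset a^{\mathbb Q},\qquad\pi(E_2)\subset b^{\mathbb Q}.$$

Put $T=\{p,q\}\cup\mathcal Y$. For $t\in T$, define a word $W_t$ and a subgroup $C_t\le G_0$ as follows:

| $t$ | $W_t$ | $C_t$ |
|---|---|---|
| $p$ | $s_1b^{n_1}s_1\cdots b^{n_{18}}s_1$ | $E_1$ |
| $q$ | $s_2a^{n_1}s_2\cdots a^{n_{18}}s_2$ | $E_2$ |
| $y\in\mathcal Y$ | $\prod_{i=1}^{18}(s_1b^{n_i}s_1s_2)$ | $E_1\cap E_2$ |

The exponents $n_i=n_i(t)$ are positive integers, distinct for distinct pairs $(i,t)$.

*Case II.* Write $G=\langle s_1\rangle*G_0$, with $G_0=F(a,q)\times F(b,p)\le H$ and a single edge $e_1$ with group $E_1=1$. Let $\pi:G\to H$ be the inclusion on $G_0$ and kill $s_1$. Put $T=\mathcal Y$. For each $t\in T$, take $W_t$ and $C_t$ as in the first row, again with all exponents distinct.

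In both cases, let $\varphi$ send $t\in T$ to $W_t$, and send every other generator to the element of $G_0$ with the same name. The defining relations hold, so $\varphi$ is a homomorphism. We have:

* $C_t$ commutes with every syllable of $W_t$;
* $\pi(C_t)$ commutes with $t$ in $H*F$;
* $\pi$ sends the edge groups and the syllables of every $W_t$ into $\bar A$;
* $\pi\varphi=\psi$ on the generators outside $T$.

### 6.2. Proof of Proposition 6.1

By monotonicity and Proposition 5.1, it suffices to prove $\operatorname{scl}(\psi g)\le\operatorname{scl}(\varphi g)$.

Write $g=k_1t_1^{\pm1}\cdots k_lt_l^{\pm1}$ cyclically, where $t_i\in T$ and the $k_i$ are possibly empty words in the other generators. Represent $\varphi g$ by the corresponding loop in the graph of spaces for the splitting above. Let each $k_i$ occupy an interval of positive length.

Let $S$ be admissible of degree $D$ for this loop. We must show that $2D\operatorname{scl}(\psi g)\le-\chi(S)$.

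**Step 1: remove paired occurrences.** An *occurrence* is an interval of $\partial S$ reading one of the substituted words $W_t^{\pm1}$. A *bridge* is a properly embedded arc from the initial point of an occurrence of $W_t$ to the terminal point of an occurrence of $W_t^{-1}$, representing an element $k\in C_t$.

Choose a largest family of disjoint bridges that uses each occurrence at most once. Let $\kappa$ be the number of unused occurrences.

Each bridge and its two occurrences form three sides of a thin rectangle in $S$. The fourth side represents $W_t^{-1}kW_t=k$. Remove these rectangles to obtain $S_0$. Homotope the map so that the newly exposed sides lie in the vertex space of $G_0$.

The boundary of $S_0$ consists of the $\kappa$ unused occurrences, $\kappa$ intervening *gaps* in that vertex space, and possibly whole circles in that vertex space.

**Step 2: unused occurrences are expensive.** Cut $S_0$ as in Section 2. Call a corner *inner* if it lies inside an unused occurrence. The inner corners are the syllables $s_i^{\pm1}$, $a^{\pm n}$, $b^{\pm n}$, and the trivial corners in $G_0$ between consecutive syllables $s_1^{\pm1}$ and $s_2^{\pm1}$.

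A *pure disk* is a disk piece bounded by a polygon all of whose corners are inner. It has at least two corners, since
$$s_i\notin E_i,\qquad b^n\notin E_1,\qquad a^n\notin E_2\qquad(n\ne0),$$
and a trivial inner corner joins different edges. A *pure bigon* is a pure disk with exactly two corners.

We claim that each unused occurrence has at least 18 inner corners outside pure bigons.

Suppose a corner $b^n$ of an occurrence of $W_t^{\pm1}$ lies in a pure bigon. The other corner lies in $G_0$ between two crossings of $e_1$. It therefore has the form $b^{n'}$, and $b^{n+n'}\in E_1$. Hence $n'=-n$. Since the exponents are distinct, it is the corresponding corner of an occurrence of $W_t^{\mp1}$. The sides of the bigon thus join corresponding points of the two occurrences and have labels in $E_1$. The same argument applies to $a^n$ and $E_2$.

No arc joining corresponding points can have its label in $C_t$. Otherwise, slide its ends along the two occurrences. Since $C_t$ commutes with all syllables of $W_t$, this produces a further bridge, contradicting maximality. This proves the claim for the first two rows of the table, and hence also in Case II.

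For the third row, consider a corner $b^{n_i}$, the next corner $s_1$, and the trivial corner after that. Suppose all three lie in pure bigons. Consecutive bigons share an arc, so all three join corresponding corners of the same two occurrences. The last bigon has trivial corners, one side in $E_1$ and one side in $E_2$. Its side labels therefore lie in $E_1\cap E_2=C_t$, which is impossible. There are 18 disjoint triples of this form, and the argument for $W_t^{-1}$ is symmetric. This proves the claim.

Let $\nu$ be the number of inner corners, and let $\nu'\ge18\kappa$ be the number outside pure bigons. The number of pure disks is at most
$$\frac{\nu-\nu'}2+\frac{\nu'}3\le\frac\nu2-3\kappa .$$
The number of cutting arcs is $(\nu+\kappa)/2$. Let $S_1$ be the union of the pieces that are not pure disks. By (1),
$$-\chi(S_1)+3\kappa\le-\chi(S_0).\tag{10}$$

**Step 3: rebuild the surface over $H*F$.** Map $S_1$ to a $K(H*F,1)$ using $\pi$, sending the base segments to the base point. Every inner corner and every cut side now represents an element of $\bar A$.

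Attaching a band mapped to the base point raises $-\chi$ by one. Such a band can split a boundary word $uv$ into $u$ and $v$, or join two boundary words $u$ and $v$ into $uv$.

First, use $\kappa$ bands to split off each gap as a separate boundary circle. The remainders of the polygons represent elements of $\bar A$.

Next, add annuli with boundary $t+t^{-1}$, so that there is one circle $t^{\pm1}$ for each unused occurrence of $W_t^{\pm1}$. This is possible because $t$ has exponent sum zero in $g$. It does not change $\chi$.

Then use at most $2\kappa$ bands to join the gap circles and the letter circles in their original order on $\partial S_0$. Apart from loops in $\bar A$, the boundary is now a copy of $\partial S_0$ in which each $W_t$ is replaced by $t$ and all other labels are mapped by $\pi$. By (10), this surface has $-\chi\le-\chi(S_0)$.

Finally, glue back the rectangles of Step 1. Their sides now read $t,\ \pi(k),\ t^{-1},\ \pi(k)^{-1}$. This word is trivial, so the map extends over them.

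We obtain a surface $S_2$ with $-\chi(S_2)\le-\chi(S)$. Its boundary consists of positive powers of $\psi g$, of total degree $D$, and loops in $\bar A$.

A component with a power of $\psi g$ in its boundary is not a disk, because $\psi g$ has nonzero scl and hence infinite order. Any other component is an unchanged piece of $S_1$ having only inner corners, and it is not a disk by the definition of $S_1$. Lemma 2.1 gives
$$2D\operatorname{scl}(\psi g)\le-\chi(S_2)\le-\chi(S).\qquad∎$$

## 7. Three-manifolds and right-angled Artin groups

By monotonicity, the inclusion of a retract preserves scl.

**Proof of Corollary B.** The splitting
$$A(P_4)=\langle p,a\rangle*_{\langle a\rangle}\langle a,b\rangle*_{\langle b\rangle}\langle b,q\rangle$$
is reduced and not nested. By Theorem A(2), this group has an element of irrational scl.

Take two copies of $(\text{pair of pants})\times S^1$. Glue them along one boundary torus of each, exchanging the base and fibre directions. The result is a compact orientable graph manifold with fundamental group
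$$(F(b,p)\times\langle a\rangle)*_{\langle a,b\rangle}(F(a,q)\times\langle b\rangle)=A(P_4).$$
Its double is a closed orientable graph manifold that retracts onto it. ∎

**Proof of Theorem C.** Clearly (1) implies (2).

Induced subgraphs define retracts. The two forbidden graphs define $A(P_4)$ and $(F_2\times F_2)*\mathbb Z$, and both groups have elements of irrational scl by Proposition 6.1. So (2) implies (3).

Assume (3). We use Seinsche's theorem [12]: a graph with at least two vertices and no induced $P_4$ is either disconnected or a join.

First suppose that the graph also has no induced 4-cycle. Then one of the two factors of any join is complete. By induction, $G$ is built from $\mathbb Z$ by free products and direct products with $\mathbb Z$.

Nested trees are closed under both operations. For a free product, join the two trees by an edge with trivial group. For a product with $\mathbb Z$, multiply all vertex and edge groups by $\mathbb Z$. Hence $G$ is PQL by Theorem A(1).

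Now suppose that the graph has an induced 4-cycle. By (3) it is connected, so it is a join. Thus $G=G'\times G''$, where both factors are PQL by induction on the number of vertices.

Bavard duality [1, Theorem 2.79] says that $\operatorname{scl}(c)$ is the supremum of $\phi(c)/2D(\phi)$ over homogeneous quasimorphisms $\phi$ with nonzero defect $D(\phi)$. Every homogeneous quasimorphism on $G'\times G''$ is a sum $\phi'+\phi''$ of homogeneous quasimorphisms on the factors, and its defect is $D(\phi')+D(\phi'')$. So for a chain $c$ with projections $c'$ and $c''$,
$$\operatorname{scl}_G(c)=\max\{\operatorname{scl}_{G'}(c'),\operatorname{scl}_{G''}(c'')\}.$$
Therefore $G$ is PQL. ∎
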